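# The critical index for maximal bilinear Bochner–Riesz means

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical index for almost everywhere convergence of bilinear Bochner–Riesz means on $L^{p_1}(\mathbb R^n)\times L^{p_2}(\mathbb R^n)$, for all $n\ge2$ and $2\le p_1\le p_2\le\infty$. It equals
$$\max\Big\{0,\ n-1-\frac n{p_1}-\frac n{p_2},\ \frac{n-1}4-\frac n{2p_2}\Big\}.$$
The same number is the critical index for the maximal inequality in the plane, and in every dimension in which the sharp linear square function estimate or local smoothing estimate holds. We also obtain sharp results in a range with $p_1<2$.

## 1. Introduction

Let $n\ge2$ and $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Define
$$\mathcal B_R^\alpha(f,g)(x)=\frac1{(2\pi)^{2n}}\iint\Big(1-\frac{|\xi|^2+|\eta|^2}{R^2}\Big)_+^\alpha\hat f(\xi)\hat g(\eta)e^{ix\cdot(\xi+\eta)}d\xi\, d\eta$$
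and $\mathcal B_*^\alpha(f,g)=\sup_{R>0}|\mathcal B_R^\alpha(f,g)|$. We study the convergence $\mathcal B^\alpha_R(f,g)\to fg$ and the inequality
$$\|\mathcal B_*^\alpha(f,g)\|_p\lesssim\|f\|_{p_1}\|g\|_{p_2}.\tag{1}$$
Throughout,
$$1<p_1\le p_2\le\infty,\qquad \frac1p=\frac1{p_1}+\frac1{p_2}\le1.$$
By symmetry this includes all pairs $p_1,p_2\ge2$. Put
$$q_n=\frac{2n}{n-1},\qquad a(r)=\frac{n-1}2-\frac nr,\qquad b(r)=\Big(\frac1r-\frac12\Big)_+,$$
and write $a_i=a(p_i)$, $b_1=b(p_1)$. Note that $a(r)$ is negative for $r<q_n$.

### The linear input

Call $q\in[q_n,\infty)$ **good** if at least one of the following holds.

- **(SF)** Stein's square function $\mathfrak G^\delta f=\big(\int_0^\infty\big|\frac{|D|^2}{t^2}\big(1-\frac{|D|^2}{t^2}\big)_+^\delta f\big|^2\frac{dt}t\big)^{1/2}$ is bounded on $L^q$ for all $\delta>a(q)-\frac12$.
- **(LS)** $\|e^{it|D|}f\|_{L^q(\mathbb R^n\times[1,2])}\lesssim\|(1-\Delta)^{\sigma/2}f\|_q$ for all $\sigma>a(q)$.

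Carbery [C] proved (SF) for $n=2$ and $q=q_2=4$. Lee, Rogers and Seeger [LRS] proved it for $q\ge2(n+2)/n$; see [L, GOW] for smaller exponents. The recent preprint [O] (see also [W]) announces (LS) at $q=q_n$ in every dimension.

### Previous results

Fixed-radius estimates were proved in [BGSY, JLV, LW]. Improving on Jeong and Lee [JL], Kaur and Shrivastava [KS] proved (1) for $p_1,p_2\ge2$ when $\alpha$ exceeds the sum of two linear indices. Even with the optimal linear input, their condition is
$$\alpha>(a_1)_++(a_2)_+.$$
He, Li and Zheng [HLZ] proved almost everywhere convergence in all dimensions, for finite exponents, when
$$\alpha>(a_1)_++(a_2)_++nb_1.\tag{2}$$
To my knowledge these are the best previous conditions. In the other direction, Jeong, Lee and Vargas [JLV] showed that $\alpha\ge a_2-\frac n{2p_1}$ is necessary for boundedness.

### New results

Define
$$\alpha_c=\max\Big\{0,\ a_1+a_2+b_1,\ \frac{a_2}2\Big\}.$$
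For $p_1\ge2$ we have $b_1=0$, and $\alpha_c$ is the number in the abstract.

**Theorem 1 (maximal inequality).**

(a) *If $q_n$ is good, in particular if $n=2$, then (1) holds for $\alpha>\max\{\alpha_c,nb_1\}$.*

(b) *If $q$ is any good exponent and $2\le p_1\le q\le p_2$, then (1) holds for*
$$\alpha>\max\Big\{a_1+a_2,\ \frac{a_2+a(q)}2+a(q)\theta(p_1)\Big\},\qquad\text{where }\ \theta(r)=\frac{(1/2-1/r)_+}{1/2-1/q}.$$

**Theorem 2 (convergence).** *Let $n\ge2$ and $\alpha>\max\{\alpha_c,nb_1\}$. Then $\mathcal B_R^\alpha(f,g)\to fg$ almost everywhere as $R\to\infty$, for all $f\in L^{p_1}$ and $g\in L^{p_2}$.*

The means of general $f,g$ are defined by (5) below.

**Theorem 3 (sharpness).** *Let $n\ge2$ and $0\le\alpha<\alpha_c$. Then $\mathcal B_1^\alpha$ is not bounded from $L^{p_1}\times L^{p_2}$ to $L^p$. Moreover, there are $f\in L^{p_1}$ and $g\in L^{p_2}$, with locally integrable Fourier transforms, such that $\limsup_{R\to\infty}|\mathcal B_R^\alpha(f,g)|=\infty$ on a set of positive measure.*

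The threshold $\max\{\alpha_c,nb_1\}$ is strictly below (2) whenever $p_1<q_n<p_2$. It is sharp for all $p_1,p_2\ge2$, and also for $p_1<2$ when $nb_1\le\alpha_c$. For example:

| Spaces | Previous threshold | Critical index |
|---|---|---|
| $L^2\times L^\infty$, $n=2$ | $1/2$ | $1/4$ |
| $L^2\times L^\infty$, $n\ge3$ | $(n-1)/2$ | $(n-2)/2$ |
| $L^{p}\times L^\infty$, $n=2$, $8/5\le p\le8/3$ | at least $1/2$ | $1/4$ |

To my knowledge, the improved bounds are new even for a single radius.

Theorems 2 and 3 are unconditional in all dimensions. Theorem 1(a) rests on published results for $n=2$; for $n\ge3$ its hypothesis is the result announced in [O]. Theorem 1(b) can be used without [O]. For every good $q$ and $2\le p_1<q<p_2$, it strictly improves the threshold $a_2+a(q)\theta(p_1)$ given by the method of [KS]. With $q=2(n+2)/n$ it already gives the sharp index $(n-2)/2$ on $L^2\times L^\infty$ for $n\ge4$.

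We do not treat the endpoint $\alpha=\alpha_c$, and we do not claim sharpness when $nb_1>\alpha_c$.

### Method

As in [JLV, JL, KS], we dominate the operator by a product of two square functions. Those papers estimate the factors in $L^{p_1}$ and $L^{p_2}$. We first localize in space, and then measure the second factor in $L^{q_n}$, however large $p_2$ is. The first factor must then be measured in a space with exponent larger than $p_1$, where dispersion gives a gain.

Below, $M$ is the Hardy–Littlewood maximal operator, and $\varepsilon>0$ is arbitrarily small and may change from line to line.

## 2. Reduction to Schrödinger averages

Fix a smooth radial $\chi$ equal to $1$ for $|\xi|\le2$ and to $0$ for $|\xi|\ge4$. Put
$$\Pi_k=\chi(2^{-k}D),\qquad P_k=\Pi_k-\Pi_{k-1},\qquad U_t=e^{it\Delta}.$$
Thus $\Pi_{k+1}\Pi_m=\Pi_m$ for $m\le k$. By the dispersive estimate and integration by parts, the kernel $K_{m,t}$ of $U_t\Pi_m$ satisfies
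$$|K_{m,t}(x)|\lesssim2^{mn}(1+4^m|t|)^{-n/2},\tag{3}$$
$$|K_{m,t}(x)|\lesssim2^{mn}(1+2^m|x|)^{-n-1}\quad\text{if }\ |x|\ge2^{m+4}|t|\ \text{ or }\ 4^m|t|\le4.\tag{4}$$

Let $\alpha>0$. For $u\ge0$ write $(1-u)_+^\alpha=\psi(u)+h(u)$, where $\psi\in C_c^\infty(\mathbb R)$ and $h$ is $(1-u)_+^\alpha$ times a smooth function equal to $0$ for $u\le\frac12$ and to $1$ for $u\ge\frac34$. Then $\psi(0)=1$, and
$$h(u)=\int H(t)e^{-itu}dt,\qquad|H(t)|\lesssim(1+|t|)^{-1-\alpha}.$$
For $\lambda=2^J$, $J=0,1,2,\dots$, let $h_\lambda$ be the part of this integral over $\lambda/2<|t|\le\lambda$ (over $|t|\le1$ if $\lambda=1$). Each $h_\lambda$ is smooth, and $\sum_\lambda h_\lambda=h$ uniformly.

The function $\Phi(\xi,\eta)=\chi(\xi)\chi(\eta)-\chi(16\xi)\chi(16\eta)$ equals $1$ when $\frac12\le|\xi|^2+|\eta|^2\le4$. For $2^k\le R<2^{k+1}$, let $\Psi_R$ and $T_{\lambda,R}$ be the bilinear operators with symbols
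$$\psi\Big(\frac{|\xi|^2+|\eta|^2}{R^2}\Big)\qquad\text{and}\qquad h_\lambda\Big(\frac{|\xi|^2+|\eta|^2}{R^2}\Big)\Phi(2^{-k}\xi,2^{-k}\eta).$$
If $\hat f,\hat g$ are locally integrable, then
$$\mathcal B_R^\alpha(f,g)=\Psi_R(f,g)+\sum_\lambda T_{\lambda,R}(f,g).\tag{5}$$
Each operator on the right has a Schwartz kernel, and we use (5) as the definition for general $f\in L^{p_1}$, $g\in L^{p_2}$. In the ranges of Theorems 1 and 2, our estimates show that the series converges absolutely almost everywhere. For finite exponents they also show that it is the continuous extension from Schwartz functions.

Clearly $|\Psi_R(f,g)|\lesssim Mf\,Mg$. For the other terms, put $I_1=[-1,1]$ and $I_\lambda=\{\lambda/8\le|t|\le\lambda\}$ for $\lambda\ge2$. Suppressing $\lambda$ in the notation, define
$$G_kf=\Big(\frac1\lambda\int_{I_\lambda}|U_{4^{-k}t}\Pi_{k+1}f|^2dt\Big)^{1/2}.$$
The symbol $e^{-it(|\xi|^2+|\eta|^2)}$ corresponds to the product $U_tf\cdot U_tg$, and
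$$\Pi_k\otimes\Pi_k-\Pi_{k-4}\otimes\Pi_{k-4}=\sum_{l=0}^3(\Pi_k\otimes P_{k-l}+P_{k-l}\otimes\Pi_{k-4}).$$
Cauchy–Schwarz in $t$ therefore gives, for $2^k\le R<2^{k+1}$,
$$|T_{\lambda,R}(f,g)|\lesssim\lambda^{-\alpha}\sum_{l=0}^3\big[G_k(\Pi_kf)\,G_k(P_{k-l}g)+G_k(P_{k-l}f)\,G_k(\Pi_{k-4}g)\big].\tag{6}$$

## 3. A local off-diagonal estimate

**Lemma 4.** *If $q$ is good, then $\|G_0f\|_q\lesssim\lambda^{a(q)+\varepsilon}\|f\|_q$.*

This type of implication is standard (compare [LRS]); we include a proof.

*Proof.* We first show that
$$S_\nu f=\Big(\int(1+t^2)^{-\nu}|U_tP_0f|^2dt\Big)^{1/2}$$
is bounded on $L^q$ for $\nu>a(q)+\frac12$.

Assume (SF). Put $\delta=\nu-1$ and $\tilde f=|D|^{-2}e^{|D|^2}P_0f$, so that $\|\tilde f\|_q\lesssim\|f\|_q$. The Gamma integral gives
$$\int_0^\infty e^{-it\tau}e^{-\tau}(\tau-|D|^2)_+^\delta|D|^2\tilde f\,d\tau=\Gamma(\nu)(1+it)^{-\nu}U_tP_0f.$$
Since $e^{-2\tau}\tau^{2\delta+3}$ is bounded, Plancherel's theorem in $t$ gives $S_\nu f\lesssim\mathfrak G^\delta\tilde f$ pointwise.

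Assume (LS). Rescaling and Hölder's inequality in $t$ give, for $L\ge1$,
$$\Big\|\Big(\frac1L\int_{L\le|t|\le2L}|e^{it|D|}P_0f|^2dt\Big)^{1/2}\Big\|_q\lesssim L^{a(q)+\varepsilon}\|f\|_q.$$
The times $|t|\le1$ contribute $O(Mf)$. Hence the analogue of $S_\nu$ for $e^{it|D|}$ is bounded on $L^q$. In polar coordinates,
$$e^{it|D|}P_0f(x)=\int e^{it\rho}\phi_x(\rho)d\rho,\qquad U_tP_0f(x)=\int e^{-itu}\frac{\phi_x(\sqrt u)}{2\sqrt u}du,$$
with $\phi_x$ supported in $[1,4]$. The two square functions at $x$ are, up to a constant, the $H^{-\nu}(\mathbb R)$ norms of these two densities. These norms are comparable, by the local invariance of Sobolev spaces under diffeomorphisms.

Thus $S_\nu$ is bounded in both cases. Now write $\Pi_1=\Pi_{m_0}+\sum_{m_0<m\le1}P_m$ with $m_0=-\lceil J/2\rceil$. By (4), the first term contributes $O(Mf)$ to $G_0f$. By rescaling the bound for $S_\nu$, the term $P_m$ contributes $O((4^m\lambda)^{a(q)+\varepsilon}\|f\|_q)$ in $L^q$. Sum over $m$. ∎

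We also need
$$\|U_tf\|_{L_x^{2n/(n-2)}L_t^2}\lesssim\|f\|_2.\tag{7}$$
For $n\ge3$ this follows by Minkowski's inequality from the endpoint Strichartz estimate $\|U_tf\|_{L^2_tL_x^{2n/(n-2)}}\lesssim\|f\|_2$ of [KT]. For $n=2$ the spatial exponent is $\infty$, and (7) follows from Plancherel's theorem in $t$ and Cauchy–Schwarz in $\omega$, applied to
$$U_tf(x)=c\int_0^\infty e^{-itu}\int_{S^1}\hat f(\sqrt u\,\omega)e^{i\sqrt u\,x\cdot\omega}d\omega\,du.$$

For a cube $Q$ with centre $x_Q$ and side $\ell(Q)$, let $w_Q$ be the probability density proportional to $(1+|y-x_Q|/\ell(Q))^{-n-1}$. Write
$$\|F\|_{s,Q}=|Q|^{-1/s}\|F\|_{L^s(Q)},\qquad\langle f\rangle_{r,Q}=\|f\|_{L^r(w_Q)}.$$

**Proposition 5.** *Let $q$ be good, $1\le r\le q$, and $\max(2,r)\le s\le\infty$. If $\ell(Q)=\lambda2^{-k}$, then*
$$\|G_kf\|_{s,Q}\lesssim\lambda^{\gamma(r,s)+\varepsilon}\langle f\rangle_{r,Q},$$
*where*
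$$\gamma(r,s)=\max\Big\{a(s)+b(r),\ \ \frac n2\Big(\frac1r-\frac1s\Big)+a(q)\theta(r),\ \ nb(r)\Big\}.$$
*For $r\le2$ no good exponent is needed.*

*Proof.* By scaling, take $k=0$. If $C$ is large, (4) gives $G_0(f1_{(CQ)^c})\lesssim\langle f\rangle_{1,Q}$ on $Q$. A global bound $\|G_0f\|_s\lesssim\lambda^\beta\|f\|_r$ therefore implies the local bound with exponent $(\beta+\frac nr-\frac ns)_+$. This gives the following exponents.

| $(1/r,1/s)$ | Source | Local exponent |
|---|---|---|
| $\mathsf A=(\frac12,\frac12)$ | unitarity, $\beta=0$ | $0$ |
| $\mathsf B=(\frac12,\frac12-\frac1n)$ | (7), $\beta=-\frac12$ | $\frac12$ |
| $\mathsf C=(\frac12,0)$ | (7) and Bernstein's inequality, $\beta=-\frac12$ | $\frac{n-1}2$ |
| $\mathsf D=(1,0)$ | (3), $\beta=-\frac n2$ | $\frac n2$ |
| $\mathsf E=(\frac1q,\frac1q)$ | Lemma 4 | $a(q)+\varepsilon$ |
| $\mathsf C'=(\frac1q,0)$ | $\mathsf C$ and Hölder's inequality | $\frac{n-1}2$ |
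| $\mathsf D'=(1,\frac12)$ | $\mathsf D$ and Hölder's inequality | $\frac n2$ |

Apply Riesz–Thorin interpolation to the linear map $f\mapsto U_t\Pi_1f(x)$, from $L^r(w_Q)$ to $L^s(Q;L^2(I_\lambda))$. It yields:

- the first entry of the maximum on the polygons $\mathsf{BCC'E}$ and $\mathsf{BCD}$;
- the second entry on $\mathsf{ABE}$ and $\mathsf{ABD}$;
- the third entry on $\mathsf{ADD'}$.

Indeed, each entry is affine on each of the indicated polygons and has the tabulated values at its vertices. The five polygons cover the stated range. ∎

## 4. Summation over scales and proof of Theorem 1

Fix $\lambda=2^J$ and a good $q$. For a dyadic cube $Q$, define $k(Q)$ by $\ell(Q)=\lambda2^{-k(Q)}$. Call a pair $(r,s)$ as in Proposition 5 **admissible for $v$** if either $2\le r\le v\le\infty$ or $1\le r<v<2$.

The next two lemmas are of a standard kind. The use of large subsets $E_Q$ follows Frazier and Jawerth [FJ], and Lemma 7 is a variant of an inequality of Burkholder and Gundy [BG].

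**Lemma 6.** *Let $(r,s)$ be admissible for $v$, let $0\le j\le J+3$, and put $c_Q=\langle P_{k(Q)-j}f\rangle_{r,Q}$. There are sets $E_Q\subset Q$ with $|E_Q|\ge\frac34|Q|$ such that*
$$\big\|\,\|(c_Q1_{E_Q})_Q\|_{\ell^s}\big\|_v\lesssim\|f\|_v,$$
*uniformly in $\lambda$ and $j$.*

*Proof.* We may assume $s=\max(2,r)$. For $v<\infty$ take $E_Q=Q$.

If $r<v<2$, then $c_Q\lesssim(M|P_{k(Q)-j}f|^r)^{1/r}$ on $Q$. Apply the Fefferman–Stein inequality in $L^{v/r}(\ell^{2/r})$ and the Littlewood–Paley inequality.

If $2\le r\le v<\infty$, then for $\phi\ge0$,
$$\int\phi\sum_Qc_Q^r1_Q\lesssim\int M\phi\sum_k|P_kf|^r\lesssim\|\phi\|_{(v/r)'}\|f\|_v^r,$$
and duality gives the claim.

Finally, let $v=\infty$ and $\|f\|_\infty=1$. We claim that for every dyadic cube $Q_0$,
$$\sum_{Q\subset Q_0}|Q|c_Q^r\le C_0|Q_0|.$$
The contribution of $f1_{5Q_0}$ is controlled by the case $v=r$. For $f'=f1_{(5Q_0)^c}$, the function $P_{k(Q)-j}f'$ is $O(1)$ everywhere. It is $O(\ell(Q)/\ell(Q_0))$ on $3Q_0$, because $2^{j-k(Q)}\le8\ell(Q)$. Also $\int_{(3Q_0)^c}w_Q\lesssim\ell(Q)/\ell(Q_0)$. So $f'$ contributes $O(\ell(Q)/\ell(Q_0))$ to $c_Q^r$, and the claim follows.

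Set
$$E_Q=\Big\{x\in Q:\sum_{Q'\subset Q}c_{Q'}^r1_{Q'}(x)\le4C_0\Big\}.$$
Chebyshev's inequality gives $|E_Q|\ge\frac34|Q|$. Any finite family of cubes with $x\in E_Q$ has a largest member, so $\sum_Qc_Q^r1_{E_Q}(x)\le4C_0$. ∎

**Lemma 7.** *Let $1\le v<\infty$ and $v\le s\le\infty$. For each dyadic $Q$, let $Z_Q\ge0$ be supported in $Q$ with $\|Z_Q\|_{s,Q}\le z_Q$, and let $E_Q\subset Q$ satisfy $|E_Q|\ge\frac12|Q|$. Put $V=\|(z_Q1_{E_Q})_Q\|_{\ell^s}$. Then $\|\sup_QZ_Q\|_v\lesssim\|V\|_v$.*

*Proof.* If $s=v$, then $\int\sup_Q Z_Q^v\le\sum_Q|Q|z_Q^v\le2\int V^v$.

Let $s>v$. For $\tau>0$ put $\Omega=\{V>\tau\}$. The cubes with $|Q\cap\Omega|>\frac14|Q|$ have a union of measure at most $4|\Omega|$. Every other cube satisfies $|E_Q\setminus\Omega|\ge\frac14|Q|$. If $s=\infty$, these other cubes have $z_Q\le\tau$, which proves the lemma. If $s<\infty$, Chebyshev's inequality applied to them gives
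$$|\{\sup_QZ_Q>\tau\}|\le4|\Omega|+4\tau^{-s}\int_{V\le\tau}V^s.$$
Multiply by $\tau^{v-1}$ and integrate in $\tau$. ∎

**Proposition 8.** *Suppose that $(r_i,s_i)$ is admissible for $p_i$, $i=1,2$, and that $\frac1{s_1}+\frac1{s_2}=\frac1p$. Then (1) holds for $\alpha>\gamma(r_1,s_1)+\gamma(r_2,s_2)$.*

*Proof.* Let $A_i=\lambda^{\gamma(r_i,s_i)+\varepsilon}\ge1$. The argument does not use the ordering of $p_1,p_2$. By (5), (6) and symmetry, it suffices to prove, for $0\le i\le4$ and $0\le l\le3$,
$$\Big\|\sup_kG_k(\Pi_{k-i}f)\,G_k(P_{k-l}g)\Big\|_p\lesssim(J+1)A_1A_2\|f\|_{p_1}\|g\|_{p_2}.\tag{8}$$
For $p=\infty$ this is immediate from Proposition 5. Let $p<\infty$, and decompose
$$\Pi_{k-i}=\Pi_{k-J-4}+\sum_{j=i}^{J+3}P_{k-j}.\tag{9}$$
Put $d_Q=\langle P_{k(Q)-l}g\rangle_{r_2,Q}$, and let $E'_Q$ be the corresponding sets from Lemma 6.

For a term $P_{k-j}$, put $c_Q=\langle P_{k(Q)-j}f\rangle_{r_1,Q}$, with corresponding sets $E_Q$. With $k=k(Q)$, set
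$$Z_Q=1_Q\,G_k(P_{k-j}f)\,G_k(P_{k-l}g).$$
Hölder's inequality and Proposition 5 give $\|Z_Q\|_{p,Q}\lesssim A_1A_2c_Qd_Q$. Apply Lemma 7 with $v=s=p$ and the sets $E_Q\cap E_Q'$. Since
$$\|(c_Qd_Q1_{E_Q\cap E'_Q})\|_{\ell^p}\le\|(c_Q1_{E_Q})\|_{\ell^{s_1}}\|(d_Q1_{E'_Q})\|_{\ell^{s_2}},$$
Hölder's inequality and Lemma 6 bound this term by $CA_1A_2\|f\|_{p_1}\|g\|_{p_2}$.

For the first term of (9), estimate (4) gives
$$\sup_{x\in Q}G_k(\Pi_{k-J-4}f)(x)\lesssim\langle f\rangle_{1,Q}\lesssim\inf_{x\in Q}Mf(x),\qquad k=k(Q).\tag{10}$$
Hence $Z_Q=1_Q\,G_k(\Pi_{k-J-4}f)\,G_k(P_{k-l}g)$ satisfies $\|Z_Q\|_{s_2,Q}\lesssim A_2d_Q\inf_QMf$. Apply Lemma 7 with $v=p$, $s=s_2$ and the sets $E_Q'$. Here
$$V\lesssim A_2\,Mf\,\|(d_Q1_{E_Q'})\|_{\ell^{s_2}},$$
so $\|V\|_p\lesssim A_2\|f\|_{p_1}\|g\|_{p_2}$. This proves (8). ∎

**Proof of Theorem 1.** If $\frac1{s_1}=\frac1p-\frac1q$, then
$$a(s_1)=a_1+a_2-a(q),\qquad\frac n2\Big(\frac1{p_1}-\frac1{s_1}\Big)=\frac{a_2-a(q)}2.\tag{11}$$

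For (b), take this $s_1$, together with $r_1=p_1$ and $r_2=s_2=q$. Since $\gamma(q,q)=a(q)$, Proposition 8 and (11) give the stated condition.

For (a), take $q=q_n$, so that $a(q)=0$. If $p_1\ge q_n$, use $(r_i,s_i)=(q_n,p_i)$, for which $\gamma(r_i,s_i)=a_i$.

If $p_1<q_n$, define
$$\frac1{s_2}=\max\Big\{\frac1{q_n},\frac1{p_2},\frac1p-\frac12\Big\},\qquad\frac1{s_1}=\min\Big\{\frac1p-\frac1{q_n},\frac1{p_1},\frac12\Big\}.$$
Then $\frac1{s_1}+\frac1{s_2}=\frac1p$ and $2\le s_2\le\min(q_n,p_2)$. Take $r_2=s_2$, so that $\gamma(r_2,s_2)=0$. Take $r_1=p_1$ if $p_1\ge2$, and take $r_1<p_1$ arbitrarily close to $p_1$ otherwise. By continuity of $\gamma$, it remains to compute $\gamma(p_1,s_1)$.

- If $\frac1{s_1}=\frac1p-\frac1{q_n}$, it equals $\max\{a_1+a_2+b_1,\frac{a_2}2,nb_1\}$, by (11).
- If $s_1=p_1$, then $2\le p_1<q_n$, and it equals $0$.
- If $s_1=2$, then $p_1\le2$, and it equals $nb_1$.

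In each case it is at most $\max\{\alpha_c,nb_1\}$. ∎

## 5. Proof of Theorem 2

Fix a dyadic cube $Q_0$ of side $1$. In the spirit of Carbery, Rubio de Francia and Vega [CRV], we replace Lemma 4 by a local $L^2$ estimate. We use the Kato smoothing inequality (see [KPV]):
$$\int_{\mathbb R}\int_{Q_0}|U_tP_mf|^2dx\,dt\lesssim2^{-m}\|f\|_2^2,\qquad m\in\mathbb Z.\tag{12}$$

**Lemma 9.** *Let $1\le\rho=2^k\le\lambda$ and $1\le v\le\infty$. Then $\|G_kf\|_{L^2(Q_0)}\lesssim\lambda^\varepsilon\Theta_v(\rho)\|f\|_v$, where*
$$\Theta_v(\rho)=\begin{cases}(\lambda/\rho)^{a(v)},&v\ge q_n,\\ (\lambda/\rho^2)^{a(v)+b(v)},&v\le q_n,\ \rho^2\le\lambda,\\ (\rho^2/\lambda)^{nb(v)},&v\le q_n,\ \rho^2\ge\lambda.\end{cases}$$

*Proof.* Put $t_0=\lambda/\rho^2$, so that
$$(G_kf)^2\le t_0^{-1}\int_{|t|\le t_0}|U_t\Pi_{k+1}f|^2dt.$$

First let $v\ge q_n$. Let $m_0$ be the least integer with $2^{m_0}\ge\max(t_0^{-1/2},t_0^{-1})$. Then $k-J/2\le m_0\le k$. Write $\Pi_{k+1}=\Pi_{m_0}+\sum_{m_0<m\le k+1}P_m$, and put $L_m=2^mt_0\in[1,2\lambda/\rho]$.

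For the piece with index $m$, let $f_m$ be the restriction of $f$ to the ball of radius $CL_m$ about $x_{Q_0}$. By (4), $f-f_m$ contributes $O(Mf)$ on $Q_0$, and $\|Mf\|_{L^2(Q_0)}\lesssim\|f\|_v$. For $m>m_0$, (12) bounds the contribution of $f_m$ by a constant times
$$L_m^{-1/2}\|f_m\|_2\lesssim L_m^{a(v)}\|f\|_v\lesssim(\lambda/\rho)^{a(v)}\|f\|_v.$$
It remains to treat $\Pi_{m_0}$. If $t_0\ge1$, then $4^{m_0}t_0\le4$, and this whole piece is $O(Mf)$ by (4). If $t_0<1$, then $L_{m_0}\le2$, and unitarity bounds the contribution of $f_{m_0}$ by $C\|f_{m_0}\|_2\lesssim\|f\|_v$. There are $O(J+1)$ pieces, so the case $v\ge q_n$ is proved.

For $v=2$, unitarity and (7) give the bound $\min(1,t_0^{-1/2})=\Theta_2(\rho)$. For $v=1$, (3) and the definition of $I_\lambda$ give $t_0^{-n/2}=\Theta_1(\rho)$. Interpolating between $v=1$ and $v=2$, and between $v=2$ and $v=q_n$, finishes the proof. ∎

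Put $F_kf=\sum_{i=0}^4G_k(\Pi_{k-i}f)$. By (6),
$$\sup_{R\ge1}|T_{\lambda,R}(f,g)|\lesssim\lambda^{-\alpha}\sup_{k\ge0}F_kf\,F_kg.$$
Write $\alpha^*=\max\{\alpha_c,nb_1\}$.

*The scales $0\le k<J$.* The product $\Theta_{p_1}(\rho)\Theta_{p_2}(\rho)$ is monotone in $\rho$ on each of $[1,\lambda^{1/2}]$ and $[\lambda^{1/2},\lambda]$. Since $p_2\ge2$, its values at $\rho=1,\lambda^{1/2},\lambda$ are
$$\lambda^{a_1+a_2+b_1},\qquad\lambda^{((a_1)_++(a_2)_+)/2},\qquad\lambda^{nb_1}.$$
All three are at most $\lambda^{\alpha^*}$, because $a_1\le a_2$. Lemma 9 and Cauchy–Schwarz give
$$\Big\|\sup_{0\le k<J}F_kf\,F_kg\Big\|_{L^1(Q_0)}\lesssim\lambda^{\alpha^*+\varepsilon}\|f\|_{p_1}\|g\|_{p_2}.\tag{13}$$

*The scales $k\ge J$.* We claim that, for $1<v\le\infty$,
$$\Big\|\sup_{k\ge J}F_kf\Big\|_{L^1(Q_0)}\lesssim\lambda^{nb(v)+\varepsilon}\|f\|_v.\tag{14}$$
The dyadic cubes with $k(Q)\ge J$ that meet $Q_0$ are contained in $Q_0$. Use (9). Its first term contributes $O(Mf)$, by (10).

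For the other terms, take $r=2$ if $v\ge2$, and $r$ slightly below $v$ otherwise. Note that $\gamma(r,2)=nb(r)$. Apply Lemma 7 in $L^1$, with $s=2$, to $Z_Q=1_QG_{k(Q)}(P_{k(Q)-j}f)$ for $Q\subset Q_0$. The resulting $V$ is supported in $Q_0$, so Proposition 5 and Lemma 6 give
$$\|V\|_1\le\|V\|_v\lesssim\lambda^{nb(v)+\varepsilon}\|f\|_v.$$
Summing over $j$ proves (14).

Combining (13) and (14), we obtain
$$\Big\|\sup_{R\ge1}|T_{\lambda,R}(f,g)|\Big\|_{L^{1/2}(Q_0)}\lesssim\lambda^{\alpha^*-\alpha+\varepsilon}\|f\|_{p_1}\|g\|_{p_2}.$$
Since $\alpha>\alpha^*$ and $Q_0$ is arbitrary,
$$\sum_\lambda\sup_{R\ge1}|T_{\lambda,R}(f,g)|<\infty\quad\text{almost everywhere.}$$

For fixed $\lambda$, the kernel of $T_{\lambda,R}$ has the form $2^{2kn}K(2^ky,2^kz)$, where $K$ lies in a bounded subset of $\mathcal S(\mathbb R^{2n})$ and $\int K=0$. So at every common Lebesgue point of $f$ and $g$ we have $T_{\lambda,R}(f,g)\to0$, and likewise $\Psi_R(f,g)\to fg$, as $R\to\infty$. Dominated convergence in the series (5) proves Theorem 2. ∎

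## 6. Proof of Theorem 3

In this section $\lambda$ is a large real parameter, and $c$ denotes nonzero constants.

Define $\mathcal J$ by $\mathcal J(|x|)=\int_{S^{n-1}}e^{ix\cdot\omega}d\omega$. Every derivative of $\mathcal J(u)$ is $O((1+u)^{-(n-1)/2})$. For $u\ge1$, $\mathcal J(u)$ is a sum of $e^{\pm iu}$ times symbols of order $-\frac{n-1}2$, with leading term $cu^{-(n-1)/2}\cos(u-\frac{n-1}4\pi)$.

For $\varphi\in C_c^\infty(\mathbb R)$ and fixed $\tau>0$, define $g_{\varphi,\tau}$ by $\hat g_{\varphi,\tau}(\xi)=\varphi^{(n)}(\lambda(\tau-|\xi|^2))$. Thus
$$g_{\varphi,\tau}(x)=c\int\varphi^{(n)}(\lambda(\tau-u))\,u^{n/2-1}\mathcal J(\sqrt u\,|x|)\,du.$$
For $|x|\le\lambda$, moving the $n$ derivatives off $\varphi$ gives the bound $\lambda^{-n-1}(1+|x|)^{(n+1)/2}$. For $|x|\ge\lambda$, integrating by parts against $e^{\pm i\sqrt u|x|}$ gives the bound $\lambda^{-1}|x|^{-(n-1)/2}(\lambda/|x|)^N$. Hence $|g_{\varphi,\tau}(x)|\lesssim_N\lambda^{-(n+1)/2}(1+|x|/\lambda)^{-N}$, and
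$$\|g_{\varphi,\tau}\|_v\lesssim\lambda^{-1-a(v)},\qquad1\le v\le\infty.\tag{15}$$

**Example 1: two focusing waves.** Take $f=g_{\varphi_1,1/2}$ and $g=g_{\varphi_2,1/2}$. In polar coordinates,
$$\mathcal B_1^\alpha(f,g)(0)=c\lambda^{-2-\alpha}\Big(\iint(u+u')_+^\alpha\varphi_1^{(n)}(u)\varphi_2^{(n)}(u')\,du\,du'+O(\lambda^{-1})\Big).$$
The function $u_+^\alpha$ is not a polynomial, so its distributional derivative of order $2n$ is nonzero. We can therefore choose $\varphi_1,\varphi_2$ so that the double integral is nonzero. When $p_1\ge2$, (15) gives
$$|\mathcal B_1^\alpha(f,g)(0)|\gtrsim\lambda^{a_1+a_2+b_1-\alpha}\|f\|_{p_1}\|g\|_{p_2}.\tag{16}$$

**Example 2: inequality (16) for $p_1<2$.** Fix $0\le\beta\in C_c^\infty((0,1))$ with $\beta(2^{-1/2})>0$. Let
$$\hat f(\xi)=\beta(|\xi|)e^{i\lambda|\xi|},\qquad\hat g(\eta)=\beta(|\eta|)e^{-i\lambda\sqrt{1-|\eta|^2}}.$$
The asymptotics of $\mathcal J$ give $|f(x)|\lesssim\lambda^{-(n-1)/2}(1+||x|-\lambda|)^{-N}$. The phase $\sqrt{1-|\eta|^2}$ has definite Hessian, so stationary phase gives $|g(x)|\lesssim\lambda^{-n/2}(1+|x|/\lambda)^{-N}$. Thus
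$$\|f\|_{p_1}\lesssim\lambda^{(n-1)b_1},\qquad\|g\|_{p_2}\lesssim\lambda^{-1/2-a_2}.$$
Put $\rho=\sqrt{1-|\eta|^2}$ and substitute $|\xi|=\rho-u$. For $\phi\in C_c^\infty(\mathbb R)$ we have the standard expansion
$$\int_0^\infty u^\alpha\phi(u)e^{-i\lambda u}du=\Gamma(\alpha+1)(i\lambda)^{-1-\alpha}\phi(0)+O(\lambda^{-2-\alpha}).$$
It gives, uniformly for $\eta\in\operatorname{supp}\hat g$,
$$\int(\rho^2-|\xi|^2)_+^\alpha\hat f(\xi)d\xi=c\lambda^{-1-\alpha}e^{i\lambda\rho}\big(\rho^{\alpha+n-1}\beta(\rho)+O(\lambda^{-1})\big).$$
The factor $e^{i\lambda\rho}$ cancels the phase of $\hat g$, so $|\mathcal B_1^\alpha(f,g)(0)|\gtrsim\lambda^{-1-\alpha}$. Since $a_1=-\frac12-nb_1$, this is (16).

**Example 3: a fixed function against a focusing wave.** A low-frequency bump is also paired with a focusing wave in [JLV]. Here we test on the whole bump, away from the focus.

Choose a real $\varphi$ with $\int u_+^\alpha\varphi^{(n)}(u)du\ne0$. Choose a nonzero $\hat f\ge0$ in $C_c^\infty$, supported so close to $0$ that
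$$W(x)=\iint(u-|\xi|^2)_+^\alpha\hat f(\xi)\varphi^{(n)}(u)e^{ix\cdot\xi}du\,d\xi$$
satisfies $W(0)\neq0$. Fix an annulus $\mathcal A=\{r_0\le|x|\le2r_0\}$ in the unit ball on which $|W|\gtrsim1$.

Put $R=\lambda^{1/2}$ and $g(x)=g_{\varphi,1}(Rx)$. For $x\in\mathcal A$,
$$\begin{aligned}\mathcal B_R^\alpha(f,g)(x)&=c\lambda^{-1-\alpha}\iint(u-|\xi|^2)_+^\alpha\hat f(\xi)\varphi^{(n)}(u)e^{ix\cdot\xi}\Big(1-\frac u\lambda\Big)^{\frac n2-1}\mathcal J\Big(R|x|\sqrt{1-\tfrac u\lambda}\Big)du\,d\xi\\&=c\lambda^{-1-\alpha}\big(W(x)\mathcal J(R|x|)+O(R^{-(n+1)/2})\big).\end{aligned}$$
We have $|\mathcal J(R|x|)|\gtrsim\lambda^{-(n-1)/4}$ on a subset of $\mathcal A$ whose measure is bounded below. By (15), $\|g\|_{p_2}\lesssim\lambda^{-1-a_2-n/(2p_2)}$. On that subset, therefore,
$$|\mathcal B_R^\alpha(f,g)|\gtrsim\lambda^{a_2/2-\alpha}\|f\|_{p_1}\|g\|_{p_2}.\tag{17}$$

**Unboundedness.** If $0\le\alpha<\alpha_c$, the exponent of $\lambda$ is positive in (16) or in (17). In the first case, use Bernstein's inequality $\|\mathcal B_1^\alpha(f,g)\|_\infty\lesssim\|\mathcal B_1^\alpha(f,g)\|_p$. In the second, use the fact that $\mathcal B_R^\alpha$ and $\mathcal B_1^\alpha$ have the same operator norm. Either way, $\mathcal B^\alpha_1$ is unbounded.

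**Divergence.** We use a bilinear form of the Banach principle. Let $X_v$ be the Fréchet space of $f\in L^v$ with $\hat f\in L^1_{\rm loc}$, with seminorms $\|f\|_v$ and $\int_{|\xi|\le N}|\hat f|$. On $X=X_{p_1}\times X_{p_2}$,
$$\sup_{R\le N}\|\mathcal B_R^\alpha(f,g)\|_\infty\le\int_{|\xi|\le N}|\hat f|\int_{|\eta|\le N}|\hat g|.$$
Suppose that the last assertion of Theorem 3 fails. Then $\mathcal B_*^\alpha(f,g)<\infty$ almost everywhere for every $(f,g)\in X$. Given $\varepsilon>0$, the sets
$$Y_N=\big\{(f,g):|\{|x|\le1:\mathcal B_*^\alpha(f,g)(x)>N\}|\le\varepsilon\big\}$$
cover $X$, and they are closed by Fatou's lemma. By Baire's theorem, some $Y_N$ has an interior point $(f_0,g_0)$. Writing $B=\mathcal B_R^\alpha$, we have
$$B(f,g)=B(f_0+f,g_0+g)-B(f_0+f,g_0)-B(f_0,g_0+g)+B(f_0,g_0).$$
So $|\{|x|\le1:\mathcal B_*^\alpha(f,g)>4N\}|\le4\varepsilon$ for all $(f,g)$ near $0$. By homogeneity,
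$$(f_m,g_m)\to0\text{ in }X\quad\Longrightarrow\quad\mathcal B_*^\alpha(f_m,g_m)\to0\text{ in measure on the unit ball.}\tag{18}$$

If $\alpha<a_2/2$, take the pairs $(\lambda^{-\varepsilon}f,\lambda^{-\varepsilon}g/\|g\|_{p_2})$ from Example 3. They tend to $0$ in $X$, since $\hat g$ is supported in $|\eta|\ge R/2$. For small $\varepsilon$, (17) contradicts (18).

If $\alpha<a_1+a_2+b_1$, let $f_\lambda,g_\lambda$ be the functions of Example 1 or 2, normalized in $L^{p_1}$ and $L^{p_2}$. Their Fourier supports lie in a fixed annulus. Put $u_\lambda=\mathcal B_1^\alpha(f_\lambda,g_\lambda)$, so that $\|u_\lambda\|_\infty\to\infty$. After translating $f_\lambda$ and $g_\lambda$, we may assume $|u_\lambda(0)|\ge\frac12\|u_\lambda\|_\infty$.

The functions $u_\lambda/\|u_\lambda\|_\infty$ have spectrum in $\{|\xi|\le2\}$. By Bernstein's inequality and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a nonzero bounded function with compact spectrum. The limit is real analytic, so it is nonzero almost everywhere. Hence $|u_\lambda|\to\infty$ almost everywhere along this subsequence.

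For each integer $m\ge1$, choose $\lambda$ so that $|u_\lambda(mx)|\ge m^2$ on at least half of the unit ball. The pairs
$$\big(m^{-1}f_\lambda(m\,\cdot),\ m^{-1}g_\lambda(m\,\cdot)\big)$$
tend to $0$ in $X$, because their norms tend to $0$ and their Fourier supports leave every compact set. Their means at radius $m$ equal $m^{-2}u_\lambda(mx)$. This contradicts (18). ∎
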